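# Classical Limit of the Néel Order Parameter in Heisenberg Antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In three or more dimensions, the spontaneous staggered magnetization of the spin-$S$ Heisenberg antiferromagnet, divided by $S$, is proved to converge as $S\to\infty$ to the spontaneous magnetization of the classical model, uniformly in $T/S^2$. The same holds for the long-range order parameter at zero field. Large quantum spins therefore order at every temperature at which classical spins do, and not only in the range reached by infrared bounds.

---

Much of the theory of magnetism rests on treating a large spin as a classical vector. For the free energy this was justified by Lieb [1] in 1973. By convexity, his theorem also gives the magnetization in a nonzero field. It gives no lower bound on the *spontaneous* magnetization, because an arbitrarily small change in the free energy can round off a corner. The question left open is whether $S\to\infty$ can be interchanged with the thermodynamic limit and the removal of the field. We show that for the Heisenberg antiferromagnet it can.

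Néel order was proved by Dyson, Lieb and Simon [2], who extended the infrared bounds of Fröhlich, Simon and Spencer [3] to quantum spins. For large $S$ their lower bound on the order parameter tends to the classical infrared bound. On the simple cubic lattice this bound is positive only for $T/S^2<1.32$, whereas the classical model is found numerically to order up to $1.44$ [4]. Biskup, Chayes and Starr [5] transferred to large spin those classical transitions that can be proved by chessboard estimates, which do not include this one. We know of no earlier result that covers the whole ordered phase or identifies the limiting order parameter in it.

The paper makes three points.

1.) The Néel order parameter converges to its classical value, uniformly in temperature. This holds whether it is defined by an infinitesimal field or by long-range order.

2.) Coherent states and the infrared bound reduce this assertion to a property of the classical model. Quantum fluctuations could select any translation invariant classical Gibbs state, so we must exclude a state with less order than the one selected by a field.

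3.) We prove that property. Its analogues are known for Ising models [6,7,8] and, at almost every temperature, for plane rotators [9]. Those proofs use a monotonicity in the couplings that is not available for three components. We use the Lee–Yang theorem in its place.

Let $d\ge3$ and let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even. Put $H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$, summed over nearest-neighbor bonds, and $\hat s_x=(-1)^x\mathbf S_x/S$. With $\operatorname{tr}$ the normalized trace and $\beta=S^2/T$, the pressure is

$$p_S(\beta,h)=\lim_{L\to\infty}|\Lambda|^{-1}\ln\operatorname{tr}\exp\Big[-\beta H/S^2+h\sum_x\hat s^3_x\Big].\tag{1}$$

The two order parameters are $m_S(\beta)=\partial_hp_S(\beta,0+)$ and $\sigma_{S,L}(\beta)=|\Lambda|^{-1}\langle|\sum_x\hat s_x|^2\rangle^{1/2}$, where the thermal average is taken at $h=0$.

The classical model has unit vectors $s_x\in\mathbb R^3$, with normalized uniform measure $ds$, and

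$$p(\beta,h)=\lim_{L\to\infty}|\Lambda|^{-1}\ln\int ds\,\exp\Big[\beta\sum_{\langle xy\rangle}s_x\cdot s_y+h\sum_xs_x^3\Big].\tag{2}$$

Its spontaneous magnetization is $m(\beta)=\partial_hp(\beta,0+)$. Lieb's bounds [1], which also hold in finite volume, are

$$p(\beta,h)\le p_S(\beta,h)\le p\big((1+1/S)^2\beta,\,(1+1/S)h\big).\tag{3}$$

**Theorem.** *For every $d\ge3$,*

$$\lim_{S\to\infty}\ \sup_{\beta>0}|m_S(\beta)-m(\beta)|=0,\qquad \lim_{\min(S,L)\to\infty}\ \sup_{\beta>0}|\sigma_{S,L}(\beta)-m(\beta)|=0.\tag{4}$$

*In particular, if $m(\beta)>0$, there is Néel long-range order at $T=S^2/\beta$ for all sufficiently large $S$.*

The classical property that we need is the following. Let $M_R$ be the average of $s_x$ over a cube of side $R$. *Every translation invariant Gibbs state $\omega$ at $(\beta,0)$ satisfies*

$$\lim_{R\to\infty}\omega(|M_R|^2)=m(\beta)^2.\tag{5}$$

We first derive (4) from (5). Standard facts about classical Gibbs states can be found in [10].

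Take sequences $S_n,L_n\to\infty$ and $\beta_n\to\beta<\infty$. Let $\varrho$ be the Gibbs density matrix, with $\operatorname{tr}\varrho=1$. Let $|s\rangle$ be the product of the spin coherent states in the directions $(-1)^xs_x$, and put $q(s)=\langle s|\varrho|s\rangle$. Then $\mu_n=q\,ds$ is a probability measure. It is translation invariant, since $H$ is invariant under translations and time reversal. The upper symbol of $\hat s_x$ is $(1+1/S)s_x$ [1], so

$$\langle\hat s_x\cdot\hat s_y\rangle=\mu_n(s_x\cdot s_y)+O(1/S_n).$$

Completeness of the coherent states and Jensen's inequality give the Berezin–Lieb inequality $-\int q\ln q\,ds\ge-\operatorname{tr}\varrho\ln\varrho$ [1,11]. With the lower bound in (3), this shows that $\mu_n$ maximizes the classical Gibbs functional up to $o(|\Lambda|)$. Let $f$ be local and continuous, and let $p[f]$ be the pressure obtained by adding all translates of $f$ to the exponent in (2) at $h=0$. Using $\mu_n$ as a trial state, we find that every limit point $\mu$ satisfies

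$$p[f]\ge p[0]+\mu(f).\tag{6}$$

Thus $\mu$ is tangent to the pressure, and hence is a translation invariant Gibbs state.

The long wavelengths are controlled by [2]. Let $A=|\Lambda|^{-1/2}\sum_xe^{ikx}\hat s_x^\alpha$ with $k\ne0$, and let $E(k)=\sum_i(1-\cos k_i)$. The infrared bound for the Duhamel two-point function is $(A,A)\le1/(2\beta E(k))$. The double commutator $c=\langle[A^*,[\beta H/S^2,A]]\rangle$ is at most $C\beta/S^2$. The spectral representation and $t\coth t\le1+|t|$ give

$$\tfrac12\langle A^*A+AA^*\rangle\le(A,A)+\tfrac12\sqrt{c\,(A,A)}.$$

Writing $g(k)$ for the sum of the left side over $\alpha$, we obtain

$$g(k)\le\frac{3}{2\beta E(k)}+\frac{C}{S\sqrt{E(k)}}.\tag{7}$$

Let $\hat M_R$ and $\chi_R(k)$ be the averages of $\hat s_x$ and $e^{ikx}$ over the cube of side $R$. By Parseval's identity,

$$0\le\langle|\hat M_R|^2\rangle-\sigma_{S,L}^2=|\Lambda|^{-1}\sum_{k\ne0}|\chi_R(k)|^2g(k).\tag{8}$$

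For $0<\beta<\infty$, let first $n\to\infty$ and then $R\to\infty$. The right side vanishes because $1/E$ is integrable when $d\ge3$. By (5), $\sigma_{S_n,L_n}(\beta_n)\to m(\beta)$.

The same conclusion holds at the endpoints. For $\beta=0$ the inequality in (8) suffices, since $m(0)=0$. For $\beta_n\to\infty$, (7) and (8) with $R=1$ give the limit $1$, which we call $m(\infty)$. Convergence along all such sequences implies that $m$ is continuous on $[0,\infty]$ and that the convergence is uniform. This is the second half of (4).

Koma and Tasaki [12], extending a theorem of Griffiths [13], proved that $m_S\ge\liminf_L\sigma_{S,L}$. (Their factor $\sqrt3$ is included in our $\sigma$, which counts all three components.) Hence $\liminf m_{S_n}(\beta_n)\ge m(\beta)$. Conversely, convexity gives $m_S\le[p_S(\beta,h)-p_S(\beta,0)]/h$ for $h>0$. By (3), followed by $h\downarrow0$, this yields $\limsup m_{S_n}(\beta_n)\le m(\beta)$ for finite $\beta$. For $\beta=\infty$ we use $m_S\le1$. This is the first half of (4).

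It remains to prove (5), and from here on everything is classical. Fix $\beta$, write $m=m(\beta)$, and put $z_x=s_x^3$ and $w_x=s_x^1+is_x^2$.

The number $m$ is the maximum of $\omega(z_0)$ over translation invariant Gibbs states. By rotation invariance and the ergodic theorem, the limit in (5) exists and is at most $m^2$, with equality for a maximizer. We may therefore assume $m>0$. It then suffices to show that *all translation invariant Gibbs states agree on $O(3)$-invariant local functions.*

It is convenient to work with a larger set of states. Let $\mathcal G$ be the compact set of all Gibbs states at $(\beta,0)$. Consider all translation invariant probability laws on $\mathcal G$, and let $\mathcal G_*$ be the closure of the union of their supports. It contains every translation invariant Gibbs state. A closed condition that holds almost surely under each such law holds throughout $\mathcal G_*$.

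From now on $\Lambda$ is a cube, $\langle\cdot\rangle_\Lambda$ is the state with free boundary conditions, and $\tau_t$ is translation by $t$. Removing the boundary bonds shows that

$$\nu(f)\le e^{C|\partial\Lambda|}\langle f\rangle_\Lambda\tag{9}$$

for every Gibbs state $\nu$ and every $f\ge0$ depending only on spins in $\Lambda$. The same is true for any bounded nearest-neighbor interaction.

Our first tool is a form of the inequalities of Ginibre [14], Dunlop [15], and Kunz, Pfister and Vuillermot [16]. A *plane monomial* is a function $P=\operatorname{Re}\prod_jw_{x_j}\bar w_{y_j}$, where the $(x_j,y_j)$ form a finite list of oriented bonds. For a single bond $e$ we write $P_e$. A product of two plane monomials is the average of two plane monomials.

Take two copies $s,s'$ of the system and put $u_x=z_x+z_x'$ and $v_x=z_x-z_x'$. Let $\mathcal K$ consist of the sums of products of the following factors: $u_x$, $v_x$, $P'\pm P$, and nonnegative continuous local functions of the variables $|u_x|,|v_x|$. We also admit uniform limits involving a fixed finite set of sites. Write $K_1\preceq K_2$ if $K_2-K_1\in\mathcal K$. Then

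$$\int K\,ds\,ds'\ge0\qquad(K\in\mathcal K).\tag{10}$$

To see this, write $w_x=r_xe^{i\theta_x}$, so that $ds_x=dz_x\,d\theta_x/4\pi$. Each $P'\pm P$ is a polynomial with nonnegative coefficients in the quantities $r_x'\pm r_x$ and $\cos(n\cdot\theta')\pm\cos(n\cdot\theta)$. Products of the latter have nonnegative angular integrals [14]. Moreover $r_x'-r_x=u_xv_x/(r_x+r_x')$, and $r_x+r_x'$ is even in both $u_x$ and $v_x$. What remains is a monomial in the $u$'s and $v$'s, integrated against a nonnegative weight that is even in each of them. This proves (10).

For a finite set $\mathcal E$ of bonds, possibly empty, put $Y=\exp[\beta\sum_{e\in\mathcal E}P_e]$. We claim that *there is a translation invariant Gibbs state $\omega^+$ such that*

$$(\omega^+\otimes\nu)\big(K/(YY')\big)\ge0\tag{11}$$

*for all $\nu\in\mathcal G_*$, $K\in\mathcal K$ and $\mathcal E$.* Here $\nu$ governs the primed spins. The claim does not follow directly from (10), because $\nu$ need not come from ferromagnetic boundary conditions.

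To prove it, fix $0<\eta<\beta$. In the first copy, lower the coupling of the $P_e$ to $\beta-\eta$ and add a field $\eta$. Let $\omega_\eta$ be a translation invariant Gibbs state of that model. The Boltzmann exponent of the two copies is

$$\sum_{e=\langle xy\rangle}\Big[\tfrac\beta2(u_xu_y+v_xv_y)+(\beta-\eta)(P_e'+P_e)+\eta P_e'\Big]+\eta\sum_xz_x,$$

and every term belongs to $\mathcal K$.

Let $K$ be a single product of the generating factors, supported in a cube $B$. Let $G_B$ be the product of all Boltzmann factors inside $B$. We have $u_x,v_x\preceq2z_x$, and $P'\pm P\preceq2P'\preceq C\prod_jP'_{e_j}$, where the $e_j$ are the bonds of $P$. Each remaining factor of $K$ is $\preceq$ a constant. Expanding the factors containing $\eta P_e'$ and $\eta z_x$ therefore gives $\epsilon K\preceq G_B$ for small $\epsilon>0$.

Put $V=1-\epsilon K/G_B$, with $\epsilon$ so small that $V\ge\frac12$. If the cubes $B+t\subset\Lambda$, $t\in\mathcal T$, are disjoint, then (10) gives $\langle\prod_{t\in\mathcal T}\tau_tV\rangle_\Lambda\le1$ in the doubled model. By (9) and Jensen's inequality,

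$$\sum_{t\in\mathcal T}(\omega_\eta\otimes\nu)(\tau_t\ln V)\le C|\partial\Lambda|.$$

Choose for $\mathcal T$ those points of a fixed grid at which the summand is positive. Average over any translation invariant law for $\nu$, and let $\Lambda$ grow. We obtain $(\omega_\eta\otimes\nu)(\ln V)\le0$ almost surely, hence on $\mathcal G_*$.

Letting $\epsilon\to0$ gives $(\omega_\eta\otimes\nu)(K/G_B)\ge0$. This extends by linearity and continuity to all $K\in\mathcal K$ supported in $B$. We may thus multiply $K$ by all factors of $G_B$ except the plane factors on $\mathcal E$. Taking for $\omega^+$ a limit point of $\omega_\eta$ as $\eta\to0$ proves (11).

The choice $K=v_x$ shows that $\omega^+(z_x)=m$ and that $\delta_x(\nu):=m-\nu(z_x)\ge0$ on $\mathcal G_*$. Call a local function $W$ *rigid* if, for some cube $B$ and constant $C$,

$$|\nu(W)-\omega^+(W)|\le C\delta,\qquad\delta=\sum_{x\in B}\delta_x(\nu),\tag{12}$$

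for all $\nu\in\mathcal G_*$. We obtain rigid functions by a device due to Lebowitz [6].

Write $\tilde\nu(f)=\nu(f/Y)$ and $\tilde\omega(f)=\omega^+(f/Y)$, and put $[K]=(\tilde\omega\otimes\tilde\nu)(K)$ and $\kappa=\tilde\nu(1)/\tilde\omega(1)$. *If $f$ is an entire function of finitely many $z_x$, and $P$ is a plane monomial made of bonds in $\mathcal E$, then*

$$|\tilde\nu(f)-\kappa\,\tilde\omega(f)|\le C\delta,\tag{13}$$

$$|\tilde\nu(fP)-\tilde\omega(fP)|\le C(\delta+|1-\kappa|),\tag{14}$$

*with $B$ and $C$ independent of $\nu\in\mathcal G_*$.* In particular, taking $\mathcal E=\emptyset$ shows that every such $f$ is rigid.

For the proof, let $z_A$ be a monomial of degree $|A|$ in the $z_x$. We have $z_A-z_A'\in\mathcal K$. Also $Y=\sum_Pc_PP$, with $c_P>0$ for every plane monomial on $\mathcal E$, so $Y'-Y\in\mathcal K$. Apply (11) with $\nu=\omega^+$, first to $(z_A-z_A')v_x$ with no bonds removed, and then to $(z_A-z_A')(Y'-Y)$. This gives

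$$\tilde\omega(z_A)/\tilde\omega(1)\ge\omega^+(z_A)\ge m^{|A|}.$$

Since $z_xz_x'=(u_x^2-v_x^2)/4$, both functions $1\pm z_Az_A'$ belong to $\mathcal K$. Hence

$$\big|[Kz_Az_A']\big|\le[K]\qquad(K\in\mathcal K).\tag{15}$$

Take $K=v_x$, and note that $[v_x]\le[v_xYY']=\delta_x$. Then (15) says that the ratio $\kappa_A=\tilde\nu(z_A)/\tilde\omega(z_A)$ changes by at most $Cm^{-2|A|}\delta$ when $z_A$ is multiplied by $z_x$. Thus $|\kappa_A-\kappa|\le C^{|A|}\delta$.

Next take $K=P'-P$ in (15). This gives

$$|\tilde\nu(z_AP)-\kappa_A\,\tilde\omega(z_AP)|\le Cm^{-|A|}[P'-P].$$

Finally,

$$\sum_Pc_P[P'-P]=[Y'-Y]=\tilde\omega(1)(1-\kappa).$$

All terms on the left are nonnegative, so each $[P'-P]$ is $O(|1-\kappa|)$. Summing the power series of $f$ proves (13) and (14).

Our second tool is a Lee–Yang theorem for the model with defects. Let $b_x$ be the sum of the $2d$ spins adjacent to $x$. Integration over $s_x$ produces the factor $F(\beta|b_x|)$, where

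$$F(t)=\frac{\sinh t}{t}=\prod_{n\ge1}\Big(1+\frac{t^2}{n^2\pi^2}\Big).\tag{16}$$

For a finite set $X$ of even sites, put $W_X=\prod_{x\in X}F(\beta|b_x|)^{-1}$. An *elementary factor* is a function $c+c'|\sum_{y\in J}s_y|^2$ with $c>0$ and $c'\ge0$. We call $W=W_X\Phi$ *admissible* if $\Phi$ is a strictly positive uniform limit of products of elementary factors involving only neighbors of $X$.

*Let $W$ be admissible. If the translates by $t\in\mathcal T$ of a cube containing $X$ and its neighbors are disjoint and lie in $\Lambda$, then*

$$\Big\langle\prod_{t\in\mathcal T}\tau_tW\ \exp\Big[\zeta\sum_{x\in\Lambda\setminus(X+\mathcal T)}z_x\Big]\Big\rangle_\Lambda\ne0\qquad(\operatorname{Re}\zeta>0).\tag{17}$$

Without defects this is well known [17,18,19], and our proof uses the methods of those papers.

Integrate out the spins in $X+\mathcal T$, which cancels the factors $W_X$. For $0\le a<1$, the function

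$$1+as_x\cdot s_y=1-a+\tfrac a2|s_x+s_y|^2$$

is elementary. The remaining integrand is therefore a limit of products of elementary factors and factors $1+\zeta z_x/n$.

Use stereographic coordinates,

$$s=\big(\lambda+\tilde\lambda,\ -i(\lambda-\tilde\lambda),\ 1-\lambda\tilde\lambda\big)/(1+\lambda\tilde\lambda),$$

where $\tilde\lambda=\bar\lambda$ on the sphere. If instead $\lambda$ and $\tilde\lambda$ are independent points of the open unit disc, then

$$|\operatorname{Im}(s^1,s^2)|\le\frac{(|\lambda|+|\tilde\lambda|)(1-|\lambda\tilde\lambda|)}{|1+\lambda\tilde\lambda|^2}<\frac{1-|\lambda\tilde\lambda|^2}{|1+\lambda\tilde\lambda|^2}=\operatorname{Re}s^3.$$

Any sum $k$ of such vectors satisfies the same inequality, so $(k^3,ik^1,ik^2)$ has a timelike real part. Its Lorentz square is $k\cdot k$. If this square is real, the imaginary part is Lorentz orthogonal to the real part, hence spacelike or zero, and then $k\cdot k>0$. Thus no elementary factor vanishes. Neither does $1+\zeta s^3/n$, because $\zeta$ and $s^3$ both lie in the right half-plane.

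Multiply the product by $\prod_x(1+\lambda_x\tilde\lambda_x)^\ell$ with $\ell$ large. The result is a polynomial of degree at most $\ell$ in each variable, with no zeros in the open polydisc. Up to a constant, integration over a spin acts on this polynomial as

$$\lambda^i\tilde\lambda^j\mapsto\delta_{ij}\,r^j\Big/\binom\ell j,\qquad r=1.$$

For $0\le r<1$ this map preserves the absence of zeros. Indeed, it consists of polarizing $\lambda$ and $\tilde\lambda$ into $\ell$ variables each, as allowed by the Grace–Walsh–Szegő theorem, and then making $\ell$ Asano contractions. (Asano's lemma says that if $c_0+c_1\lambda+c_2\tilde\lambda+c_3\lambda\tilde\lambda$ has no zeros in the open bidisc, then $c_0+c_3r\ne0$ for $|r|<1$.) The left side of (17) is thus a locally uniform limit of functions without zeros. It is positive for real $\zeta$, so (17) follows from Hurwitz's theorem.

We now combine the two tools. *If $W$ is both admissible and rigid, then*

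$$\nu(W)\le\omega^+(W)\qquad(\nu\in\mathcal G_*).\tag{18}$$

The idea is to let dilute defects compete with a weak field. Rigidity makes the field win completely once the ratio of field to defect density exceeds a finite value. Analyticity then forces it to win at every ratio.

Normalize $\omega^+(W)=1$ and suppose that (18) fails. After decomposing into extremal states, we have a translation invariant law on extremal Gibbs states under which $\nu(W)>1$ with positive probability. Let $\gamma_BW$ be the conditional expectation of $W$ given the spins outside a cube $B$. For extremal $\nu$ it converges almost surely to $\nu(W)$ as $B$ grows. We can therefore fix a large $B$ and $a>0$ such that $\nu(\ln\gamma_BW)>a$ with positive probability.

Choose a grid whose translates of $B$ are disjoint and nonadjacent. By translation invariance of the law, each large $\Lambda$ contains a set $\mathcal T_\Lambda$ of at least $c|\Lambda|$ grid points, with $B+t\subset\Lambda$, such that a single $\nu$ satisfies $\nu(\tau_t\ln\gamma_BW)>a$ at all of them. The Markov property, Jensen's inequality and (9) give

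$$\Big\langle\prod_{t\in\mathcal T}\tau_tW\Big\rangle_\Lambda\ge e^{a|\mathcal T|-C|\partial\Lambda|}\qquad(\mathcal T\subset\mathcal T_\Lambda).\tag{19}$$

Choose integers $N$ with $|\partial\Lambda|\ll N\ll|\Lambda|$, and put $\epsilon=N/|\Lambda|$. Order $\mathcal T_\Lambda$ uniformly at random, and let $\mathcal T(\rho)$ consist of its first $\lfloor\rho N\rfloor$ points. For $0\le\rho\le1$ and $h\ge0$, define

$$D_\Lambda(\rho,h)=\frac1N\,\mathbb E\ln\Big\langle\prod_{t\in\mathcal T(\rho)}\tau_tW\ \exp\Big[\epsilon h\sum_{x\in\Lambda}z_x\Big]\Big\rangle_\Lambda-mh.\tag{20}$$

These functions are uniformly Lipschitz up to jumps of order $1/N$. A subsequence therefore converges locally uniformly to a Lipschitz function $D$. By (19), $D(1,0)\ge a$. The logarithm of the partition function without defects is $|\Lambda|p(\beta,\epsilon h)+O(|\partial\Lambda|)$, so $D(0,h)=0$.

The function $D(1,h)$ is analytic for $h>0$. To see this, delete the field on $X+\mathcal T(1)$, which changes (20) by $O(\epsilon h)$. By (17), the resulting function is analytic for $\operatorname{Re}h>0$. Its real part is at most $C+2|h|$, and it is bounded at $h=1$. These functions thus form a normal family.

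We also have, in the sense of distributions,

$$|\partial_\rho D|\le-C\,\partial_hD.\tag{21}$$

For the proof, let $\mu$ be the random finite-volume state with the defects and field appearing in (20). Then

$$-\partial_hD_\Lambda=\mathbb E\,|\Lambda|^{-1}\sum_x\big(m-\mu(z_x)\big).$$

The next defect is uniformly distributed over at least $c|\Lambda|/2$ points. Hence

$$N\big|D_\Lambda(\rho+1/N,h)-D_\Lambda(\rho,h)\big|\le\frac2c\,\mathbb E\,|\Lambda|^{-1}\sum_{t:\,B+t\subset\Lambda}|\ln\mu(\tau_tW)|.$$

View $\mu$ from a uniformly chosen site, extending it arbitrarily outside $\Lambda$. The field and the density of defects tend to zero. Thus, along any sequence with bounded $h$, every limit point of the law of this random state is a translation invariant law on $\mathcal G$. By (12), the last right side is at most $-C\partial_hD_\Lambda+o(1)$, uniformly for bounded $h$. Passing to the limit gives (21).

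Integrate (21) along the lines of slopes $\pm C$. For $h\ge C$ this gives

$$0=D(0,h+C)\le D(1,h)\le D(0,h-C)=0.$$

By analyticity, $D(1,h)=0$ for every $h>0$. This contradicts $D(1,0)\ge a$ and proves (18).

We apply (18) twice. Fix $\nu\in\mathcal G_*$. The first application shows that *the variables $|b_x|$, with $x$ even, have the same joint law under $\nu$ and $\omega^+$.*

Put $g_{n,x}=(n^2\pi^2+\beta^2|b_x|^2)^{-1}$. For $|a_x|<1$ and any integers $n_x\ge1$, the function

$$W=\prod_{x\in X}(1+a_xg_{n_x,x})\tag{22}$$

is admissible, since it merely changes the constant term in one factor of (16) at each $x$.

It is also rigid. Let $\varphi_n(t)=\sin(n\pi\sqrt t)/\sqrt t$, an entire function. Integrate $\varphi_n(|\xi|^2)e^{\beta\xi\cdot b_x}$ over the unit ball in two ways: in polar coordinates, and by writing $\xi=(s^1,s^2,ts^3)$ with $s$ on the sphere and $|t|\le1$. With $z=s^3$, the result is

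$$(-1)^{n+1}2\pi n\,F(\beta|b_x|)\,g_{n,x}=\int ds\,e^{\beta s\cdot b_x}\,z^2\int_{-1}^1\varphi_n(1-z^2+t^2z^2)\,e^{\beta(t-1)zb_x^3}\,dt.$$

Thus $g_{n,x}$ is the conditional expectation, given the odd spins, of an entire function of finitely many third components. The even spins are conditionally independent, so the same is true of (22). Rigidity follows from (13).

By (18), $\omega^+(W)-\nu(W)\ge0$. This difference is affine in each $a_x$, so its average over the cube $|a_x|<1$ equals its value at the center, which is zero. It therefore vanishes identically, and $\nu$ and $\omega^+$ agree on all products $\prod_xg_{n_x,x}$.

The functions $(n^2\pi^2+t)^{-1}$ span a dense subspace of $C[0,4d^2\beta^2]$. Indeed, if a signed measure $\alpha$ annihilates them, then $\int(1+ct)^{-1}d\alpha(t)$ is analytic near $c=0$ and vanishes at every $c=(n\pi)^{-2}$, so all moments of $\alpha$ vanish. This proves the equality of the joint laws.

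The second application concerns *short products*, meaning the functions $s_y\cdot s_{y'}$ where $y$ and $y'$ have a common neighbor in $X$. Let $\mathcal E$ be the set of bonds meeting $X$, and put $f=\exp[-\beta\sum_{x\in X}z_xb_x^3]$. If $G$ depends only on odd spins and $\psi$ only on the spins in $X$, the Gibbs property gives

$$\tilde\nu(fG\psi)=\nu(W_XG)\int\psi\,ds.\tag{23}$$

We have just shown that $\nu(W_X)=\omega^+(W_X)$. Hence (13) and (23), with $G=\psi=1$, give $|1-\kappa|\le C\delta$.

A polynomial in the short products is a linear combination of terms $z_A\operatorname{Re}\prod_jw_{y_j}\bar w_{y_j'}$. Multiply such a term by $\psi=\prod_j|w_{x_j}|^2$, where $x_j\in X$ is adjacent to $y_j$ and $y_j'$. It becomes $z_AP$, with $P$ a plane monomial on $\mathcal E$. By (14) and (23), $W_XG$ is therefore rigid for every polynomial $G$ in the short products.

We claim that

$$\Delta(G):=\omega^+(W_XG)-\nu(W_XG)=0\tag{24}$$

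for all these $G$. This is known for $G=1$. Suppose that it holds for products of fewer than $n$ short products. The function $W_X\prod_{j=1}^n(1+\frac12s_{y_j}\cdot s_{y_j'})$ is admissible and rigid. By (18) and the induction hypothesis,

$$\Delta\Big(\prod_{j=1}^ns_{y_j}\cdot s_{y_j'}\Big)\ge0.$$

Sum this over all neighbors $y_j,y_j'$ of fixed sites $x_j\in X$. The sum is $\Delta(\prod_j|b_{x_j}|^2)$, which is zero by the first application. Every term must then vanish, and (24) follows.

Since $1/W_X$ is a uniform limit of polynomials in the short products, the weight $W_X$ can be removed from (24). As $X$ was arbitrary, the scalar products of odd spins at lattice distance two have the same joint law under $\nu$ and $\omega^+$.

These scalar products determine all the others. In any Gibbs state, three spins at distinct sites are almost surely linearly independent, so a spin is determined by its scalar products with three known spins. The spins adjacent to the origin are determined up to $O(3)$; fix a representative.

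Suppose that the spins adjacent to an even site $x$ are known. The site $x+e_1+e_2+e_3$ is at distance two from each of $x+e_1$, $x+e_2$ and $x+e_3$, so its spin is known too. We then know three of the spins adjacent to $x+e_1+e_2$, and hence all of them. Steps of the form $\pm e_i\pm e_j$, $i\ne j$, connect all even sites.

The Gram matrix of all odd spins therefore has the same law under $\nu$ and $\omega^+$. The conditional expectation of an $O(3)$-invariant local function, given the odd spins, is a function of that Gram matrix. This proves (5) and completes the proof of the theorem.

We end by noting the limits of the result. Let $T_N(S)$ and $T_c$ be the suprema of the temperatures at which the quantum and classical models are ordered. The theorem gives $\liminf_S T_N(S)/S^2\ge T_c$. Above $T_c$ it shows that $m_S$ tends to zero, but not that it vanishes for finite $S$, and it provides no rate of convergence. The infrared bound (7) is the only step that needs the antiferromagnetic sign. For the quantum ferromagnet the remaining argument shows that $\lim_{R}\lim_{S,L}\langle|\hat M_R|^2\rangle=m(\beta)^2$, with $\hat s_x=\mathbf S_x/S$ and the inner limit taken along any convergent subsequence. We have not proved that these two limits can be interchanged in that case.

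**References**

[1] E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).

[2] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[3] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[4] K. Chen, A. M. Ferrenberg and D. P. Landau, Phys. Rev. B **48**, 3249 (1993).

[5] M. Biskup, L. Chayes and S. Starr, Commun. Math. Phys. **269**, 611 (2007).

[6] J. L. Lebowitz, J. Stat. Phys. **16**, 463 (1977).

[7] T. Bodineau, Probab. Theory Relat. Fields **135**, 153 (2006); A. Raoufi, Ann. Probab. **48**, 760 (2020).

[8] M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Commun. Math. Phys. **334**, 719 (2015). This paper also combines an infrared bound with a comparison of Gibbs states.

[9] A. Messager, S. Miracle-Solé and C.-E. Pfister, Commun. Math. Phys. **58**, 19 (1978); J. Fröhlich and C.-E. Pfister, Commun. Math. Phys. **89**, 303 (1983).

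[10] H.-O. Georgii, *Gibbs Measures and Phase Transitions* (de Gruyter, 1988); R. B. Israel, *Convexity in the Theory of Lattice Gases* (Princeton University Press, 1979).

[11] F. A. Berezin, Math. USSR Izv. **6**, 1117 (1972); A. Wehrl, Rep. Math. Phys. **16**, 353 (1979).

[12] T. Koma and H. Tasaki, Commun. Math. Phys. **158**, 191 (1993).

[13] R. B. Griffiths, Phys. Rev. **152**, 240 (1966).

[14] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[15] F. Dunlop, Commun. Math. Phys. **49**, 247 (1976).

[16] H. Kunz, C.-E. Pfister and P.-A. Vuillermot, J. Phys. A **9**, 1673 (1976).

[17] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[18] F. Dunlop, Commun. Math. Phys. **69**, 81 (1979).

[19] E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981).
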